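\documentclass[12pt]{article}
\usepackage[letterpaper,hmargin=1.1in,top=1in,bottom=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb{E}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hb}{\frac{\beta^2}{2}}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Cubic deviations of the overlap and slow relaxation in the low temperature SK model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Sherrington--Kirkpatrick model with Ising spins at any fixed $\beta>1$. The Gibbs probability that the overlap exceeds the Edwards--Anderson value $q_*$ by $\delta$ is shown to be $\exp(-\Theta(N\delta^3))$, for $\delta$ as small as $CN^{-2/9}$. On the same scales, a small violation $\delta$ of ultrametricity inside the support of the Parisi measure costs at least $cN\delta^3$. As a consequence, equilibrium Glauber dynamics keeps autocorrelation at least $q_*-\eps$ up to time $\exp(cN^{2/9})$. The previous lower bound for mixing from a typical start was $\exp(N^{1/10000})$, and the predicted exponent is $1/3$.
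\end{abstract}

\section{Introduction}
The Sherrington--Kirkpatrick (SK) Hamiltonian at inverse temperature $\beta$ and its partition function are
\[
H(\sigma)=\frac{\beta}{\sqrt{2N}}\sum_{i,j=1}^N g_{ij}\sigma_i\sigma_j,\qquad Z_N=2^{-N}\sum_{\sigma\in\Sigma_N}e^{H(\sigma)},
\]
where $\Sigma_N=\{-1,1\}^N$ and the $g_{ij}$ are independent standard Gaussians. Let $G$ be the Gibbs measure, and let $\langle\cdot\rangle$ denote the average over independent samples $\sigma^1,\sigma^2,\dots$ from $G$. We write $R(\sigma,\tau)=\sigma\cdot\tau/N$ and $R_{ij}=R(\sigma^i,\sigma^j)$.

For the spherical version of the model, Nguyen and Sosoe \cite{NS} computed the Laplace transform of $R_{12}$ at high temperature, up to the critical window. They asked how the overlap fluctuates around its limiting values at low temperature. The spherical question was answered by Landon and Sosoe \cite{LS}, and Du and Huang \cite{DH} have found the overlap law at $\beta=1$ for both spherical and Ising spins. Here we consider Ising spins at a fixed $\beta>1$. No contour integral is available in this case, and replica symmetry is broken.

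Let $\cP$ be the limit of $N^{-1}\log Z_N$, given by the Parisi formula \cite{Guerra,Tal06}, and let $\mu$ be the Parisi measure. We rely on two recent results.

\begin{theorem*}[Lopatto {\cite[Theorem 1.1]{Lop}}; Aronow and Lopatto {\cite[Theorem 1.4]{AL}}]
Let $\beta>1$.
\begin{enumerate}
\item The support of $\mu$ is an interval $[0,q_*]$ with $0<q_*<1$. The measure is the sum of an atom at $q_*$ and a part with a density in $C^\infty([0,q_*])$.
\item We have $N\cP-\mathbf{E}\log Z_N\le CN^{1/3}$ and $\operatorname{Var}\log Z_N\le CN^{7/15}$.
\end{enumerate}
\end{theorem*}

From now on $\beta>1$ is fixed and $N$ is large. \emph{With high probability} means with probability at least $1-CN^{-1/5}$ over the disorder. Our first result gives the order of the logarithmic Laplace transform of the overlap. The exponent $3/2$ replaces the exponent $2$ of a central limit theorem.

\begin{theorem}\label{thm:edge}
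There are $c,C,\delta_0>0$ such that, with high probability,
\begin{align}
cNs^{3/2}\le\log\big\langle e^{Ns(R_{12}-q_*)}\big\rangle&\le CNs^{3/2} &&\text{for all } CN^{-4/9}\le s\le\delta_0,\label{eq:laplace}\\
e^{-CN\delta^3}\le G^{\otimes2}(R_{12}\ge q_*+\delta)&\le e^{-cN\delta^3} &&\text{for all } CN^{-2/9}\le\delta\le\delta_0.\label{eq:tail}
\end{align}
\end{theorem}

Below $q_*$ the overlap does not concentrate. What is rigid there is the difference between the two smallest overlaps of three replicas, which vanishes for an ultrametric triple.

\begin{theorem}\label{thm:ultra}
For every $\eta>0$ there are $c,C,\delta_0>0$ such that, with high probability,
\begin{equation}\label{eq:ultra}
G^{\otimes3}\big(R_{13}=q,\ R_{23}=q+b,\ R_{12}=q+a\big)\le\exp\big(-cNab^2+CN^{1/3}\big)
\end{equation}
for all $q\in[\eta,q_*-\eta]$ and all $a,b$ with $0<b\le\min(a,\delta_0)$.
\end{theorem}

These static estimates constrain every local dynamics that preserves $G$.

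\begin{theorem}\label{thm:dyn}
For every $\eps>0$ there is $c>0$ such that, with high probability, there is a map $v:\Sigma_N\to[-1,1]^N$ with $|v|^2\le N(q_*+\eps)$ and the following property. Let $\sigma_0,\dots,\sigma_n$, $n\le\exp(cN^{2/9})$, be random configurations, each of law $G$, such that consecutive ones differ in at most $cN$ coordinates. Then, with probability at least $1-\exp(-cN^{1/3})$,
\[
R(v(\sigma_0),\sigma_j)\ge q_*-\eps\qquad\text{for all } j\le n.
\]
\end{theorem}

No Markov property is assumed. The main example is heat-bath Glauber dynamics, with each site updated at rate one. We denote its semigroup by $P_t$.

\begin{corollary}\label{cor:glauber}
For every $\eps>0$ there is $c>0$ such that, with high probability, for all $t\le\exp(cN^{2/9})$,
\[
\sum_{\sigma,\tau}G(\sigma)P_t(\sigma,\tau)R(\sigma,\tau)\ge q_*-\eps,\qquad
G\big(\sigma:\|P_t(\sigma,\cdot)-G\|_{\mathrm{TV}}\ge\tfrac12-\eps\big)\ge1-\eps .
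\]
\end{corollary}

\paragraph{Remarks}
\begin{enumerate}
\item Aronow and Lopatto \cite{AL2} proved that the absolute overlaps are asymptotically ultrametric. For typical triples with smallest overlap in $[\eta,q_*-\eta]$, the restriction $b\le\delta_0$ is therefore automatic, and \eqref{eq:ultra} gives $ab^2=O(N^{-2/3})$. So the two smallest overlaps always agree to within $O(N^{-2/9})$, and to within $O(N^{-1/3})$ when the third is macroscopically larger.
\item The cubic laws point to overlap fluctuations of size $N^{-1/3}$ and to relaxation times $\exp(N^{1/3})$. We do not reach these scales. The loss comes from the error $\Delta=N^{1/3}$ in the Parisi formula: our proofs work down to the scale $(\Delta/N)^{1/3}$ and up to the time $\exp(c(N/\Delta)^{1/3})$. They apply unchanged with any smaller valid error $\Delta\ge N^{1/4}\log^2N$. We also do not identify the constants in Theorem \ref{thm:edge}, or prove a lower bound matching \eqref{eq:ultra}.
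\end{enumerate}

\subsection{Discussion}
The cubic tail \eqref{eq:tail} was predicted with coupled replicas by Franz, Parisi and Virasoro \cite{FPV1}, and was studied further by Billoire, Franz and Marinari \cite{BFM}. The cost of violating ultrametricity was considered by the replica method in \cite{FPV2}. Ultrametricity itself was proved by Panchenko \cite{Pan13} under the Ghirlanda--Guerra identities, and in \cite{AL2} for the unperturbed model. These are statements about the limit $N\to\infty$.

The prediction $\exp(N^{1/3})$ for the equilibrium relaxation time goes back to Rodgers and Moore \cite{RM}; see \cite{Bil} for simulations. Ben Arous and Jagannath \cite{BAJ} related spectral gaps to constrained free energies. Sellke \cite{Sel} proved exponentially slow mixing for large $\beta$ from the worst initial state, which leaves open the behavior of typical states.

The closest earlier work is the preprint \cite{OAI}. It shows that for every $\beta>1$, Glauber dynamics from a typical state has not mixed by time $\exp(N^{1/10000})$. It introduced the plan of combining a quantitative Parisi formula, three-replica ``locking'' bounds, and reference configurations drawn from $G$, and we follow that plan. Unlike \cite{OAI}, we use the results of \cite{Lop,AL}. The new ingredients are the cubic estimates, and a doubling argument that converts ultrametricity at scale $\delta$ into a lifetime $\exp(c/\delta)$. The argument also shows that the autocorrelation stays at the level $q_*$.

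The interpolation bound in Section \ref{sec:interp} is due to Guerra \cite{Guerra}, with the extensions to coupled replicas and fractional moments made by Talagrand \cite{Tal06,Tal07} and to vector spins by Panchenko \cite{Pan18}. The convexity used for the lower bound in Theorem \ref{thm:edge} is due to Chen \cite{Chen}. It was combined with the finite-size Parisi formula in \cite{AL} to study the free energy.

\subsection{Outline of the proof}
Proposition \ref{prop:guerra} bounds the partition function of $n$ replicas with a given overlap matrix by $e^{N\cG+\Delta}$. Here $\cG$ is the value of any increasing path of matrices that ends at the given one. Ultrametric trees built from $\mu$ have value exactly $n\cP$, so we need nearby paths with a smaller value.

A generic change of size $\delta$ costs $\delta^2$, which would destroy a gain of order $\delta^3$. We therefore use changes that leave the mean drift of each replica unchanged. For one and two replicas this is done in Section \ref{sec:two}. For three replicas, Lemma \ref{lem:window} gives the cubic term for all such changes. It shows that a non-ultrametric matrix can be reached at no cubic cost, by letting replica $2$ travel first with replica $3$ and then with replica $1$. This leaves replicas $1$ and $3$ closer to each other than the path prescribes, and a short final stage in which they are negatively correlated produces a strict gain. A second construction, with a Lagrange multiplier, handles the case where $a$ is of order one.

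In Section \ref{sec:dyn} we replace each $\sigma_j$ by a random nearby configuration $\tau_j$. Any three of these are close enough to independent for Theorem \ref{thm:ultra} to apply. Doubling the elapsed time then lowers the overlap by at most $CN^{-2/9}$.

\section{Notation and auxiliary results on the Parisi measure}
Constants $c,C$ may change from line to line and depend on $\beta$ and on the parameters $\eta,\eps$. We write $\mathbf{E}$ for the average over the disorder and $\E$ for auxiliary averages. Set $\Delta=N^{1/3}$. The Hamiltonian in \cite{AL} omits the diagonal terms, which only add a Gaussian constant of variance $\beta^2/2$. By Chebyshev's inequality, with high probability,
\begin{equation}\label{eq:Zlower}
\log Z_N\ge N\cP-C\Delta .
\end{equation}

Let $x(u)=\mu([0,u])$ and $x_*=x(q_*-)<1$. With primes denoting derivatives in $h$, let $\Phi(u,h)$ solve
\begin{equation}\label{eq:parisi}
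\partial_u\Phi+\hb\big(\Phi''+x(u)\Phi'^2\big)=0,\qquad\Phi(1,h)=\log\cosh h .
\end{equation}
Then $\cP=\cP(x):=\Phi(0,0)-\hb\int_0^1ux(u)\dd u$. We use the same notation $\cP(\hat x)$ for other bounded nonnegative functions $\hat x$. The function $\Phi$ is even in $h$, its spatial derivatives are bounded, and $0<\Phi''\le1$. It is smooth for $u<q_*$, and equals $\log\cosh h+\hb(1-u)$ for $u\ge q_*$.

Let $X$ solve $\mathrm{d}X_u=\beta^2x(u)\Phi'(u,X_u)\dd u+\beta\dd B_u$ with $X_0=0$. Put $M_u=\Phi'(u,X_u)$, $\chi_u=\Phi''(u,X_u)$ and $\Gamma(u)=\E M_u^2$. By It\^o's formula,
\begin{equation}\label{eq:ito}
\mathrm{d}M_u=\beta\chi_u\dd B_u,\qquad \mathrm{d}\chi_u=-\beta^2x(u)\chi_u^2\dd u+\beta\Phi'''(u,X_u)\dd B_u .
\end{equation}
In particular $\Gamma'=\beta^2\E\chi_u^2$ is Lipschitz. Minimality of $\mu$ gives $\Gamma(u)=u$ on its support \cite{AC}. Differentiating twice,
\begin{equation}\label{eq:marginal}
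\Gamma(u)=u,\qquad\beta^2\E\chi_u^2=1,\qquad\E\Phi'''(u,X_u)^2=2x(u)\E\chi_u^3\qquad(0\le u<q_*).
\end{equation}
By Girsanov's theorem and \eqref{eq:parisi}, the law of $(X_r)_{r\le u}$ has density
\begin{equation}\label{eq:girsanov}
\exp\Big(x(u)\Phi(u,X_u)-\int_{[0,u]}\Phi(r,X_r)\,\mu(\mathrm{d}r)\Big)
\end{equation}
with respect to the law of $\beta B$.

\begin{lemma}\label{lem:shape}
We have $cu\le x(u)\le Cu$ on $[0,1]$, and $\Gamma'(u)\le1-c(u-q_*)$ on $[q_*,1]$.
\end{lemma}
\begin{proof}
The upper bound on $x$ holds because the density of $\mu$ is bounded. The odd function $-\Phi'''$ solves a linear homogeneous parabolic equation with bounded coefficients, and is positive for $h>0$ at time $q_*$. By Hopf's lemma, $\Phi''''(0,0)<0$. Hence $\E\Phi'''(u,X_u)^2\ge cu$ for small $u$, and \eqref{eq:marginal} gives $x(u)\ge cu$.

Let $w$ be the density of $\beta B_{q_*}$ under Wiener measure weighted by $\exp(-\int\Phi(r,\beta B_r)\mu(\mathrm{d}r))$. It is even, and log-concave by Pr\'ekopa's theorem. So $k=w*\cosh^{-3}$ is even and log-concave, and is maximal at $0$. For $u\ge q_*$, \eqref{eq:girsanov} gives
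\[
\E\chi_u^2=e^{\beta^2(1-u)/2}\,\E\,k(\beta B_{u-q_*})\le e^{\beta^2(1-u)/2}k(0)=e^{-\beta^2(u-q_*)/2}\,\E\chi_{q_*}^2 .
\]
Thus $\Gamma'(u)\le e^{-\beta^2(u-q_*)/2}$.
\end{proof}

We need a few standard properties of the vector form of \eqref{eq:parisi}. Let $V(s)$ be a bounded, positive semidefinite $n\times n$ matrix and let $m(s)\in[0,2]$, for $0\le s\le S$. Let $F:\mathbb{R}^n\to\mathbb{R}$ have bounded derivatives of all positive orders. Consider
\begin{equation}\label{eq:vector}
\partial_s\Psi+\hb\big(\tr(V\nabla^2\Psi)+m\,\nabla\Psi^TV\nabla\Psi\big)=0,\qquad\Psi(S,\cdot)=F,
\end{equation}
and the \emph{optimal diffusion} $\mathrm{d}h=\beta^2mV\nabla\Psi\dd s+\beta V^{1/2}\dd B$, $h_0=0$. Where $m$ is constant, $e^{m\Psi}$ solves a heat equation. Along $h$ the gradient $\nabla\Psi$ is a martingale, and
\begin{equation}\label{eq:hessian}
\E\nabla^2\Psi(s,h_s)=\E\nabla^2F(h_S)+\int_s^Sm\,\mathrm{d}\,\E\big[\nabla\Psi\nabla\Psi^T\big].
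\end{equation}
The same identity from any starting point bounds the Hessian. Higher derivatives, and derivatives with respect to parameters on which $V,m,F$ depend smoothly, solve linear equations. They are bounded by the Feynman--Kac formula, which requires no ellipticity.

Finally, suppose $F$ is replaced by $F+\theta f$. The first derivative of $\Psi(0,0)$ in $\theta$ is $\E_\theta f(h_S)$, and the second lies in $[0,2\operatorname{Var}_\theta f(h_S)]$, where $\E_\theta$ refers to the corresponding optimal diffusion. Hence
\begin{equation}\label{eq:perturb}
\Psi^{F+f}(0,0)=\Psi^F(0,0)+\E f(h_S)+O\Big(\sup_{0\le\theta\le1}\E_\theta f(h_S)^2\Big).
\end{equation}

\section{An interpolation bound}\label{sec:interp}
Let $n\le3$. A \emph{path} consists of a Lipschitz family $Q(s)$, $0\le s\le S$, of symmetric $n\times n$ matrices and an \emph{exponent} $m(s)\in[0,1]$. We require $Q(0)=0$, $V=Q'\succeq0$ and $Q_{ii}(S)\le1$. Solve \eqref{eq:vector} with $F(h)=\sum_i\Phi(Q_{ii}(S),h_i)$. The \emph{value} of the path is
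\begin{equation}\label{eq:value}
\cG=\Psi(0,0)-\hb\int_0^Sm\tr(QV)\dd s-\hb\sum_i\int_{Q_{ii}(S)}^1ux(u)\dd u .
\end{equation}
A \emph{trunk} is an initial stage with $V=\one\one^T$ and $m(s)=x(s)/n$. On a trunk, $\Psi(s,h\one)/n$ solves the differential equation in \eqref{eq:parisi}.

A path is \emph{complete} if $Q_{ii}(S)=1$ for all $i$ and $m$ is nondecreasing. For a complete path and numbers $\lambda_{ij}$, define $\cG(\lambda)$ by using the terminal function
\[
F_\lambda(h)=\log2^{-n}\sum_{\omega\in\{-1,1\}^n}\exp\Big(\omega\cdot h+\sum_{i<j}\lambda_{ij}\omega_i\omega_j\Big)
\]
in \eqref{eq:value} and subtracting $\sum_{i<j}\lambda_{ij}Q_{ij}(S)$. Thus $\cG(0)=\cG$.

To \emph{complete} a path, add for each $i$ a stage in which only $Q_{ii}$ grows, up to $1$, with exponent $x(Q_{ii})$. This changes neither $\cG$ nor the off-diagonal entries of $Q(S)$. Then run all stages in the order of increasing exponent. For the paths used below, this only interleaves stages that act on disjoint groups of replicas, at times when $\Psi$ is a sum over those groups. So the value is again unchanged.

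For a matrix $Q$ with unit diagonal, let
\[
Z(Q)=2^{-nN}\sum_{\sigma^1,\dots,\sigma^n:\ R_{ij}=Q_{ij}}e^{H(\sigma^1)+\dots+H(\sigma^n)} .
\]
The Gibbs probability of the constraint is $Z(Q)/Z_N^n$. For $s\ge0$, $B\subset\Sigma_N$ and a standard Gaussian vector $y\in\mathbb{R}^N$, we also define
\begin{equation}\label{eq:fB}
f_B(m)=\frac1m\log\E_y\Big(2^{-N}\sum_{\sigma\in B}e^{H(\sigma)+\sqrt s\,y\cdot\sigma}\Big)^m .
\end{equation}

\begin{proposition}\label{prop:guerra}
Consider a complete path that ends at $Q$ and begins with a trunk of length at least $\eta>0$. With probability at least $1-\exp(-cN^{1/12})$,
\[
\log Z(Q)\le N\cG(\lambda)+\Delta .
\]
Now let $n=1$. At a time when the exponent passes the value $m_*$, apply the extra step $\Psi\mapsto m_*^{-1}\log\E e^{m_*\Psi(\cdot+B_s)}$ in the backward solution of \eqref{eq:vector}. If $\cG$ is computed from this modified solution, the same bound holds with $f_{\Sigma_N}(m_*)$ in place of $\log Z(Q)$.
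\end{proposition}
\begin{proof}
We first show that for any complete path with $m\ge m_0>0$,
\begin{equation}\label{eq:frac}
m_0^{-1}\log\mathbf{E}Z(Q)^{m_0}\le N\cG(\lambda).
\end{equation}
By continuity we may assume that $m$ takes values $m_1<\dots<m_k$ in $(m_0,1)$ on consecutive intervals. Let $Q^1,\dots,Q^k=Q$ be the values of the path at their right endpoints, and let $Q^0=0$. Let $(v_\alpha)$ be a Ruelle probability cascade on $\mathbb{N}^{k+1}$ with parameters $m_0,\dots,m_k$; see \cite[Chapter 2]{PanBook}. If $\alpha_0=\alpha_0'$, let $j$ be the largest index such that $\alpha$ and $\alpha'$ agree in the coordinates $0,\dots,j$.

Take independent copies $H^{\alpha_0}$ of $H$. Take centered Gaussian fields $Y(\alpha)\in\mathbb{R}$ with covariance $\frac{N\beta^2}{2}|Q^j|^2$, and $z_1(\alpha),\dots,z_N(\alpha)\in\mathbb{R}^n$, each with covariance $\beta^2Q^j$. Here $|\cdot|$ is the Frobenius norm. The fields are independent of each other, and independent across different values of $\alpha_0$. On tuples satisfying the constraint, compare
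\[
\sum_iH^{\alpha_0}(\sigma^i)+Y(\alpha)\qquad\text{and}\qquad\sum_{l\le N}\sum_i z_l^i(\alpha)\sigma_l^i .
\]
The covariance of the first minus that of the second is $\frac{N\beta^2}{2}1_{\alpha_0=\alpha_0'}|R-Q^j|^2$, where $R$ is the matrix of overlaps between the two tuples. This is nonnegative and vanishes on the diagonal. By Gaussian interpolation, the expectation of $\log\sum_\alpha v_\alpha2^{-nN}\sum_\sigma\exp(\cdot)$ is smaller for the first field.

For the first field, the cascade recursion evaluates this expectation as the left side of \eqref{eq:frac} plus $\frac{N\beta^2}{2}\int m\tr(QV)\dd s$. For the second, insert the factor $\exp(N\sum_{i<j}\lambda_{ij}(R_{ij}-Q_{ij}))=1$ and drop the constraint. The sum factorizes over sites and gives $N(\Psi(0,0)-\sum_{i<j}\lambda_{ij}Q_{ij})$. This proves \eqref{eq:frac}. For the last assertion of the proposition, add to both fields a term $\sqrt s\,y(\alpha)\cdot\sigma$ attached to a level of the cascade with parameter $m_*$.

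Now put $u_0=N^{-1/4}$ and $m_0=x(u_0)/n$, so that $m_0\asymp u_0$ by Lemma \ref{lem:shape}. Raise the exponent to $m_0$ on $[0,u_0]$. The function $\varphi(h)=\Psi(u_0,h\one)$ is even with bounded derivatives, so $|\varphi(h)-\varphi(0)|\le C\min(|h|,h^2)$. The new value of $\Psi(0,0)$ is therefore
\[
m_0^{-1}\log\E e^{m_0\varphi(\beta B_{u_0})}\le\E\varphi(\beta B_{u_0})+Cm_0u_0^2,
\]
while the old value is at least $\E\varphi(\beta B_{u_0})$. The integral subtracted in \eqref{eq:value} only increases. So $N\cG(\lambda)$ grows by at most $CN^{1/4}$. Markov's inequality and \eqref{eq:frac} bound the exceptional probability by $\exp(-m_0(\Delta-CN^{1/4}))$.
\end{proof}

We will use only polynomially many paths. With high probability, all the resulting bounds hold together with \eqref{eq:Zlower}.

\section{Estimates for one and two replicas}\label{sec:two}
\begin{lemma}\label{lem:scalar}
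Let $w$ be supported in an interval $[u_0,u_1]\subset[0,1]$ of length $\delta$, with $|w|\le\theta\le1$ and $\int w=0$. Suppose $\hat x=x+w\ge0$. Then
\[
\cP(\hat x)=\cP+\hb\int w(u)(\Gamma(u)-u)\dd u+O(\theta^2\delta^3).
\]
Moreover, the diffusion $\hat X$ associated with $\hat x$ satisfies $\E|\hat X_{u_1}-X_{u_1}|\le C\delta^{3/2}$.
\end{lemma}
\begin{proof}
The difference $\rho=\hat\Phi-\Phi$ vanishes for $u\ge u_1$ and solves
\[
\partial_u\rho+\hb\rho''+\beta^2x\Phi'\rho'+\hb\big(w\Phi'^2+2w\Phi'\rho'+\hat x\rho'^2\big)=0 .
\]
We may view this as a linear equation for $\rho$ with source $\hb w\Phi'^2$. Hence all spatial derivatives of $\rho$ are $O(\theta\delta)$. Differentiate once in $h$ and integrate in $u$. On $[u_0,u_1]$ this gives
\[
\rho'(u,h)=W(u)\varphi(h)+O(\theta\delta^2),\qquad W(u)=\int_u^{u_1}w,\quad\varphi=\beta^2(\Phi'\Phi'')(u_1,\cdot).
\]
Since $W(u_0)=0$, we get $\rho'=O(\theta\delta^2)$ for all $u\le u_0$. By It\^o's formula along $X$,
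\[
\rho(0,0)=\hb\,\E\int_0^1\big(wM_u^2+2wM_u\rho'+\hat x\rho'^2\big)\dd u .
\]
The third term contributes $O(\theta^2\delta^3)$. So does the second, because $\int wW=0$ and $\E[M_u\varphi(X_u)]$ is Lipschitz in $u$. This proves the expansion.

Drive $\hat X$ and $X$ by the same Brownian motion. By Gronwall's inequality their difference is $O(\delta^2)$ up to time $u_0$ and $O(\delta)$ up to time $u_1$. Therefore $\hat X_{u_1}-X_{u_1}=\beta^2\int w(u)(M_u-M_{u_0})\dd u+O(\delta^2)$, which has $L^1$ norm $O(\delta^{3/2})$.
\end{proof}

\begin{proposition}\label{prop:upper}
With high probability, for all $\delta>0$,
\[
G^{\otimes2}(R_{12}=q_*+\delta)\le\exp(-cN\delta^3+C\Delta).
\]
\end{proposition}
\begin{proof}
Let $p=q_*+\delta\le1$ and $0<\theta\le1-x_*$. Let $w=-\theta$ on the first half of $[q_*,p]$ and $w=\theta$ on the second half. Take the path with $V=\one\one^T$ and $m=(x+w)/2$ on $[0,p]$. Its exponent is nondecreasing because $\theta\le1-x_*$, and its value is $2\cP(x+w)$. By Lemma \ref{lem:shape}, $\int w(\Gamma-u)\dd u\le-c\theta\delta^3$. For a small constant $\theta$, Lemma \ref{lem:scalar} then gives $\cG\le2\cP-c\delta^3$. Complete the path, and apply Proposition \ref{prop:guerra} and \eqref{eq:Zlower}.
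\end{proof}

The matching lower bound holds for all subsets of $\Sigma_N$ at once, which will be useful in Section \ref{sec:dyn}. Write $\langle\cdot\rangle_B$ for the average over independent samples from $G(\cdot\,|B)$.

\begin{proposition}\label{prop:lower}
There is $s_0>0$ such that, with high probability, for all $s\in[0,s_0]$ and all nonempty $B\subset\Sigma_N$,
\[
\log\big\langle e^{Ns(R_{12}-q_*)}\big\rangle_B\ge cNs^{3/2}-C\big(\Delta-\log G(B)\big).
\]
\end{proposition}
\begin{proof}
Both sides are $CN$-Lipschitz in $s$, so we may assume that $Ns$ is an integer. Let $m_*=(1+x_*)/2$ and let $\delta>0$ be small. Let $\hat x=m_*$ on $[q_*-\delta',q_*+\delta]$ and $\hat x=x$ elsewhere, with $\delta'\le\delta$ chosen so that $\int(\hat x-x)=0$. Since $|\Gamma(u)-u|\le C(u-q_*)_+^2$, Lemma \ref{lem:scalar} gives
\[
\cP(\hat x)\le\cP+C\delta^3,\qquad\E\tanh^2\hat X_{q_*+\delta}=q_*+\delta+O(\delta^{3/2}).
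\]
Use the path $Q(u)=u$, $m=\hat x$, with the extra step of Proposition \ref{prop:guerra} at time $q_*+\delta$. Up to an additive constant, this step replaces $\log\cosh h$ by
\[
m_*^{-1}\log\E\cosh^{m_*}(h+B_s)=\log\cosh h+\frac s2\big(1-(1-m_*)\tanh^2h\big)+O(s^2).
\]
Apply \eqref{eq:perturb}, and take $\delta$ to be a small multiple of $\sqrt s$. Then
\begin{equation}\label{eq:fm}
f_B(m_*)\le f_{\Sigma_N}(m_*)\le N\Big(\cP+\frac s2-\frac{1-m_*}{2}\big(sq_*+cs^{3/2}\big)\Big)+\Delta .
\end{equation}

For each realization of the disorder, $f_B$ is convex on $(0,\infty)$ \cite{Chen}. Indeed, let $L(y)$ be the logarithm of the expression in parentheses in \eqref{eq:fB}; it is convex in $y$. By the Bou\'e--Dupuis formula \cite{BD}, $f_B(m)$ is the supremum over adapted controls $u$ of $\E[L(B_1+m\int_0^1u)-\frac m2\int_0^1|u|^2]$, and each of these is convex in $m$. Gaussian integration gives
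\[
f_B(1)=\log Z_N+\log G(B)+\frac{Ns}{2},\qquad f_B(2)=f_B(1)+\frac12\log\big\langle e^{NsR_{12}}\big\rangle_B .
\]
By convexity, $f_B(2)-f_B(1)\ge(f_B(1)-f_B(m_*))/(1-m_*)$. Now insert \eqref{eq:fm} and \eqref{eq:Zlower}.
\end{proof}

\section{Estimates for three replicas}
This section proves the following deterministic statement.

\begin{proposition}\label{prop:three}
For every $\eta>0$ there are $c,\delta_0>0$ with the following property. Let $q\in[\eta,q_*-\eta]$, $0<b\le\min(a,\delta_0)$ and $q+a\le q_*+\delta_0$. Then there are a complete path, with a trunk of length at least $\eta/2$, and a multiplier $\lambda$, such that the endpoint has entries $Q_{13}=q$, $Q_{23}=q+b$, $Q_{12}=q+a$, and
\[
\cG(\lambda)\le3\cP-c\,ab^2 .
\]
\end{proposition}

Our paths are perturbations of \emph{trees}. A tree is a trunk of length $q_0$, followed by a stage with $V=(e_1+e_2)(e_1+e_2)^T$ and $m=x(Q_{11})/2$. In that stage $\Psi(s,(h,h,h_3))=2\Phi(s,h)+\Phi(q_0,h_3)$. Hence a tree has value $3\cP$, and its optimal diffusion is $(X_s,X_s,X_{s\wedge q_0})$.

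\subsection{Expansion near the end of the trunk}
Write $d_{ij}=Q_{ii}+Q_{jj}-2Q_{ij}$, and let $\{i,j,k\}=\{1,2,3\}$.

\begin{lemma}\label{lem:window}
Let $q_0\in[\eta,q_*-\eta/2]$, $x_0=x(q_0)$ and $\gamma=\beta^4\E\chi_{q_0}^3$. Consider a trunk of length $q_0$ followed by a window of small length $\delta$, in which $V$ is bounded and
\begin{equation}\label{eq:balance}
m\,(V\one)_i=x_0V_{ii}+O(\delta),\qquad i=1,2,3 .
\end{equation}
Let $e_{ij}$ vanish at the start of the window and solve
\begin{equation}\label{eq:ode}
e_{ij}'=\gamma\big[(2x_0-4m)V_{ij}d_{ij}-mV_{ik}(d_{ij}+d_{ik}-d_{jk})-mV_{jk}(d_{ij}+d_{jk}-d_{ik})\big].
\end{equation}
Then, with the integral taken over the window,
\[
\cG-3\cP=-\hb\sum_{i<j}\int mV_{ij}e_{ij}\dd s+O(\delta^{7/2}).
\]
\end{lemma}
\begin{proof}
In the window let $F(s,h)=\sum_i\Phi(Q_{ii}(s),h_i)$ and $\rho=\Psi-F$. Write $M_i=\Phi'(Q_{ii},h_i)$, $\chi_i=\Phi''(Q_{ii},h_i)$ and $\iota_i=m(V\one)_i-x(Q_{ii})V_{ii}=O(\delta)$. From \eqref{eq:parisi} and \eqref{eq:vector},
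\begin{gather*}
\partial_s\rho+\hb\tr(V\nabla^2\rho)+\beta^2m\big(\nabla F+\tfrac12\nabla\rho\big)^TV\nabla\rho+\mathcal{S}=0,\\
\mathcal{S}=\hb\Big[\sum_i\iota_iM_i^2-m\sum_{i<j}V_{ij}(M_i-M_j)^2\Big].
\end{gather*}
As $\rho$ vanishes at the end of the window, $\nabla\rho=O(\delta)$. Let $h$ be the diffusion with drift $\beta^2mV(\nabla F+\frac12\nabla\rho)$ and noise $\beta V^{1/2}\mathrm{d}B$, started at $X_{q_0}\one$. Then $\rho(q_0,X_{q_0}\one)=\E[\int\mathcal{S}\dd s\,|\,X_{q_0}]$, and this is uniformly $O(\delta^2)$. Applying \eqref{eq:perturb} on the trunk gives $\Psi(0,0)=3\Phi(0,0)+\E\int\mathcal{S}\dd s+O(\delta^4)$.

The integrals in \eqref{eq:value} exceed those in $3\cP$ by the integral of $\mathcal{S}$ with each product $M_iM_j$ replaced by $Q_{ij}$. With $\tilde e_{ij}=\E(M_i-M_j)^2-d_{ij}$, we obtain
\begin{equation}\label{eq:excess}
\cG-3\cP=\hb\int\Big[\sum_i\iota_i(\E M_i^2-Q_{ii})-m\sum_{i<j}V_{ij}\tilde e_{ij}\Big]\dd s+O(\delta^4).
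\end{equation}

By \eqref{eq:balance}, the drift of $h_i$ is $\beta^2[x(Q_{ii})V_{ii}M_i+A_i+O(\delta)]$, where $A_i=m\sum_lV_{il}(M_l-M_i)$. Therefore
\[
\mathrm{d}M_i=\beta\chi_i(V^{1/2}\mathrm{d}B)_i+\beta^2\chi_i\big(A_i+O(\delta)\big)\dd s .
\]
All moments of $A_i$ are of size $O(\delta^{1/2})$. So $h_i$ is within $O(\delta^{3/2})$, in $L^2$, of a copy of $X$ run with the clock $Q_{ii}(s)$. By \eqref{eq:marginal},
\begin{equation}\label{eq:diag}
\E M_i^2=Q_{ii}+O(\delta^{3/2}),\qquad\beta^2\E\chi_i^2=1+O(\delta^{3/2}).
\end{equation}
The first sum in \eqref{eq:excess} thus contributes $O(\delta^{7/2})$.

Let $W=\beta\int V^{1/2}\mathrm{d}B$ be the noise accumulated in the window. It is independent of $X_{q_0}$, and
\[
\E(W_i-W_j)^2=\beta^2d_{ij},\qquad\E(W_i-W_j)(W_k-W_i)=-\hb(d_{ij}+d_{ik}-d_{jk}).
\]
Up to errors $O(\delta)$ in every $L^p$, we have $M_i-M_j=\chi_{q_0}(W_i-W_j)$ and $\chi_i-\chi_j=\Phi'''(q_0,X_{q_0})(W_i-W_j)$. By It\^o's formula,
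\begin{align*}
\frac{\mathrm{d}}{\mathrm{d}s}\E(M_i-M_j)^2={}&\beta^2\E\big[(V_{ii}-V_{ij})\chi_i^2+(V_{jj}-V_{ij})\chi_j^2+V_{ij}(\chi_i-\chi_j)^2\big]\\
&+2\beta^2\E\big[(M_i-M_j)(\chi_iA_i-\chi_jA_j)\big]+O(\delta^{3/2}).
\end{align*}
By \eqref{eq:diag} and the last identity in \eqref{eq:marginal}, the first expectation term is $d_{ij}'+2x_0\gamma V_{ij}d_{ij}+O(\delta^{3/2})$. The second is
\[
-\gamma m\big[4V_{ij}d_{ij}+V_{ik}(d_{ij}+d_{ik}-d_{jk})+V_{jk}(d_{ij}+d_{jk}-d_{ik})\big]+O(\delta^{3/2}).
\]
Hence $\tilde e_{ij}=e_{ij}+O(\delta^{5/2})$, and the lemma follows from \eqref{eq:excess}.
\end{proof}

\subsection{Nearly equilateral triples}
We prove Proposition \ref{prop:three} for $a\le a_0$, where $a_0$ is a small constant depending on $\eta$. Here $\lambda=0$. After a trunk of length $q_0$, run the following three stages.
\[
\begin{array}{c|c|c|c}
\text{stage}&\text{length}&V&m\\ \hline
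1&b'&(e_2+e_3)(e_2+e_3)^T&x_0/2\\
2&a'&(e_1+e_2)(e_1+e_2)^T&x(Q_{11})/2\\
3&\theta&V_*&2x_0/3
\end{array}
\qquad
V_*=\begin{pmatrix}1&1&-\frac12\\1&4&1\\-\frac12&1&1\end{pmatrix}.
\]
The matrix $V_*$ has eigenvalues $0$, $3/2$ and $9/2$. Put $\delta=a'+b'+\theta$. All three stages satisfy \eqref{eq:balance}. For small $\delta$ the exponent is nondecreasing and at most $x_0$, so the path can be completed. Let $\cE(a',b',\theta)=\cG-3\cP$.

\emph{Step 1: the cubic term.} Let $u$ be the time elapsed within a stage. In stage 1 we have $d_{23}=0$ and $d_{12}=d_{13}=u$, so all the right sides in \eqref{eq:ode} vanish. In stage 2 we have $d_{12}=b'$, $d_{23}=u$ and $d_{13}=b'+u$. Up to errors $O(\delta^2)$, this gives $e_{12}'=e_{23}'=0$ and $e_{13}'=-\gamma x_0b'$. The first two stages therefore contribute nothing at cubic order.

Stage 3 starts with $e_{12}=e_{23}=0$ and $e_{13}=-\gamma x_0a'b'$, up to $O(\delta^3)$. In this stage the derivatives $e_{ij}'$ are linear forms in $(a',b',u)$. Since $(V_*)_{13}=-1/2$, Lemma \ref{lem:window} gives
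\begin{equation}\label{eq:cubic}
\cE=P+O(\delta^{7/2}),\qquad P=-\frac{\beta^2\gamma x_0^2}{6}\,a'b'\theta+\theta^2\ell(a',b',\theta),
\end{equation}
where $\ell$ is a linear form with bounded coefficients.

\emph{Step 2: trees are critical points.} When $b'=\theta=0$ the path is a tree, so $\cE(a',0,0)=0$. We claim that $\partial_{b'}\cE$ and $\partial_\theta\cE$ also vanish there. Along the optimal diffusion of the tree, $\nabla\Psi=(M_s,M_s,M_{s\wedge q_0})$, so $\E\nabla\Psi\nabla\Psi^T=Q(s)$ by \eqref{eq:marginal}.

Insert at time $s$ a short stage with matrix $\tilde V$ and exponent $\tilde m$. This also advances the times $Q_{ii}=Q_{ii}(S)$ in the terminal function. By \eqref{eq:perturb} and \eqref{eq:parisi}, the derivative of $\Psi(0,0)$ with respect to the length of the new stage is
\[
\hb\Big[\tr\big(\tilde V\,(\E\nabla^2\Psi(s,h_s)+\tilde mQ(s))\big)-\sum_i\tilde V_{ii}\big(\E\chi_{Q_{ii}}+x(Q_{ii})Q_{ii}\big)\Big].
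\]
By \eqref{eq:hessian}, this equals
\[
\hb\Big[\tilde m\tr(\tilde VQ(s))+\int_s^Sm\tr(\tilde VV)\dd r-\sum_i\tilde V_{ii}\,x(Q_{ii})Q_{ii}\Big].
\]
This is exactly the derivative of the two terms subtracted in \eqref{eq:value}, which proves the claim.

\emph{Step 3: choice of parameters.} Rescale each stage to unit time. Since $x$ and $\Phi$ are smooth below $q_*$, the function $\cE$ is smooth in $(a',b',\theta)\in[0,c]^3$, with bounds uniform in $q_0$. By \eqref{eq:cubic}, $P$ is its Taylor polynomial of degree three, so the second derivatives of $\cE-P$ are $O(\delta^2)$. By Step 2, $\cE-P$ and its first derivatives in $b'$ and $\theta$ vanish when $b'=\theta=0$. Taylor's formula in $(b',\theta)$ gives
\[
|\cE-P|\le C(b'+\theta)^2\delta^2 .
\]

The endpoint has $Q_{13}=q_0-\theta/2$, $Q_{23}=q_0+b'+\theta$ and $Q_{12}=q_0+a'+\theta$. Take $\theta=\kappa b$ with $\kappa\le1/3$, and
\[
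q_0=q+\theta/2,\qquad b'=b-3\theta/2\ge b/2,\qquad a'=a-3\theta/2\ge a/2 .
\]
The endpoint is then the required one, and $\cE\le-(c\kappa-C\kappa^2-Ca_0)\,ab^2$. Choose $\kappa$ small, and then $a_0$ small.\qed

\subsection{Elongated triples}
It remains to treat $a\ge a_0$. Fix a small $\ell<\min(\eta,a_0)/4$. The constant $\delta_0$ will be chosen much smaller than $\ell$. We write $O_\ell$ when implied constants depend on $\ell$. Put $\epsilon=b/2$, $q_0=q+\epsilon$, and
\[
\psi(u)=\big(1-|u-q_0|/\ell\big)_+,\qquad\alpha=\psi',\qquad\|\alpha\|^2=\int\alpha^2=2/\ell .
\]
Let $p=q+a+\epsilon^2\|\alpha\|^2$ and $t=p+\epsilon^2\|\alpha\|^2$. On $[0,p]$ take
\[
V=\nu\nu^T,\qquad\nu=\big(1-\epsilon\alpha,\ 1+\epsilon\alpha,\ 1_{u\le q_0}\big),\qquad m=\begin{cases}x/3,&u\le q_0,\\x/2,&u>q_0.\end{cases}
\]
At time $p$ the off-diagonal entries are the required ones, and the diagonal is $(t,t,q_0)$. In the completion, the stage of replica 3 is interleaved with the stages of replicas 1 and 2 that come after $q_0$. The two groups no longer interact there, so the value is unchanged.

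\emph{Step 1: the path has almost no cost.} Use coordinates $(h,Y,h_3)$ with $h_1=h-\epsilon Y$ and $h_2=h+\epsilon Y$. In these coordinates $\nu$ becomes $(1,\alpha,1_{u\le q_0})$, which does not involve $\epsilon$. The terminal function is that of the tree with parameters $q_0$ and $p$, plus
\[
f=\Phi(t,h-\epsilon Y)+\Phi(t,h+\epsilon Y)-2\Phi(p,h).
\]
For the optimal diffusion of the tree, the final values are $h=X_p$, $h_3=X_{q_0}$ and $Y=\int\alpha\dd X$. By Taylor's formula, \eqref{eq:parisi} and \eqref{eq:perturb}, $\Psi(0,0)$ exceeds its value for the tree by
\begin{equation}\label{eq:change}
\epsilon^2\E[Y^2\chi_p]-\beta^2\int_p^t\big(\E\chi_p+x(u)\Gamma(p)\big)\dd u+O_\ell(\epsilon^4).
\end{equation}

To compute the first term, integrate by parts on Wiener space, using the density \eqref{eq:girsanov}. Let $\partial_\psi$ be the derivative along the shift of the trajectory $X$ by $\psi$, and let $U=\int\psi(u)M_u\,\mu(\mathrm{d}u)$. Since $\psi(p)=0$, smooth functionals $\Theta$ of the trajectory satisfy
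\[
\E[Y\Theta]=\beta^2\,\E[\partial_\psi\Theta-U\Theta].
\]
We have $\partial_\psi Y=\|\alpha\|^2$, $\partial_\psi\chi_p=0$ and $\partial_\psi M_{q_0}=\chi_{q_0}$. Both $U$ and $\partial_\psi U$ are $O(\ell)$, because $\mu$ has a bounded density near $q_0$. Hence
\begin{equation}\label{eq:ibp}
\E[Y^2\chi_p]=\beta^2\|\alpha\|^2\E\chi_p+O(\ell),\qquad\E[Y\chi_pM_{q_0}]=\beta^2\E[\chi_p\chi_{q_0}]+O(\ell).
\end{equation}
As $t-p=\epsilon^2\|\alpha\|^2$, the terms with $\E\chi_p$ cancel in \eqref{eq:change}.

We next compute the integrals in \eqref{eq:value}. Up to terms in $\epsilon^4$, $|Q(u)|^2$ equals $9u^2+12\epsilon^2\psi^2$ for $u\le q_0$, and $4u^2+8\epsilon^2\psi^2$ plus a constant afterwards. Since $2\tr(QV)=\partial_u|Q|^2$, the first subtracted term differs from that of the tree by
\[
\beta^2\epsilon^2\int x\dd(\psi^2)+O_\ell(\epsilon^4)=-\beta^2\epsilon^2\int\psi^2\dd\mu+O_\ell(\epsilon^4)=O(\ell\epsilon^2)+O_\ell(\epsilon^4).
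\]
The second subtracted term decreases by $\beta^2\int_p^tux(u)\dd u$. Finally, $|p-\Gamma(p)|\le(p-q_*)_+\le2\delta_0$. Altogether,
\begin{equation}\label{eq:cost}
\cG-3\cP\le\beta^2\int_p^tx(u)(u-\Gamma(p))\dd u+C\ell\epsilon^2+O_\ell(\epsilon^4)\le\big(C\ell+O_\ell(\delta_0)\big)\epsilon^2 .
\end{equation}

\emph{Step 2: the multiplier gives a gain.} On the completed path take $\lambda_{23}=\lambda$, $\lambda_{13}=-\lambda$ and $\lambda_{12}=0$. Then $F_\lambda=F_0+\lambda(\tanh h_2-\tanh h_1)\tanh h_3+O(\lambda^2)$. By \eqref{eq:perturb},
\begin{equation}\label{eq:lagrange}
\cG(\lambda)\le\cG+\lambda(T-2\epsilon)+C\lambda^2,\qquad T=\E\big[(\tanh h_2-\tanh h_1)\tanh h_3\big].
\end{equation}
Here $T$ is computed at the end of the optimal diffusion with $\lambda=0$, and $C$ does not depend on $\ell$.

After $q_0$ the groups $\{1,2\}$ and $\{3\}$ evolve conditionally independently, and $\nabla\Psi$ is a martingale. So $T$ is the expectation of
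\[
\big(\Phi'(t,h+\epsilon Y)-\Phi'(t,h-\epsilon Y)\big)\,\Phi'(q_0,h_3)
\]
at the end of the path before completion. Since $|\nabla f|\le C_\ell\,\epsilon(1+|Y|)$, the drift of that diffusion differs from the drift for the tree by $O_\ell(\epsilon(1+|Y|))$. By Gronwall's inequality the two diffusions are within $O_\ell(\epsilon)$ of each other in $L^2$. Using \eqref{eq:ibp}, we find
\[
T-2\epsilon=-2\epsilon\big(1-\beta^2\E[\chi_{q_0}\chi_p]+O(\ell)+O_\ell(\epsilon)\big).
\]
By \eqref{eq:ito} and \eqref{eq:marginal},
\[
1-\beta^2\E[\chi_{q_0}\chi_p]=\beta^4\,\E\Big[\chi_{q_0}\int_{q_0}^px(u)\chi_u^2\dd u\Big]\ge c_1 .
\]
Here $c_1>0$ depends only on $\eta$ and $a_0$, since $p-q_0\ge a_0/2$ and $\chi>0$.

If $\ell$ and then $\delta_0$ are small, $T-2\epsilon\le-c_1\epsilon$. Optimizing \eqref{eq:lagrange} gives $\cG(\lambda)\le\cG-c_2\epsilon^2$, with $c_2$ independent of $\ell$. Decrease $\ell$ and then $\delta_0$ until the right side of \eqref{eq:cost} is at most $c_2\epsilon^2/2$. Then $\cG(\lambda)\le3\cP-c_2b^2/8$. This completes the proof of Proposition \ref{prop:three}.\qed

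\section{Proofs of Theorems \ref{thm:edge} and \ref{thm:ultra}}
\begin{proof}[Proof of Theorem \ref{thm:edge}]
The overlap takes at most $N+1$ values, so Proposition \ref{prop:upper} gives the upper bound in \eqref{eq:tail}. It also shows that $\Lambda(s)=\langle e^{Ns(R_{12}-q_*)}\rangle$ satisfies, for all $s\ge0$,
\[
\Lambda(s)\le1+(N+1)\sup_{\delta>0}e^{Ns\delta-cN\delta^3+C\Delta}\le e^{CNs^{3/2}+C\Delta}.
\]
Proposition \ref{prop:lower} with $B=\Sigma_N$ gives $\log\Lambda(s)\ge cNs^{3/2}-C\Delta$. For $s\ge CN^{-4/9}$ the terms in $\Delta$ can be absorbed, and \eqref{eq:laplace} follows.

Let $c$ be the constant in \eqref{eq:laplace}, and define $s$ by $\delta=c\sqrt s/2$. By the Cauchy--Schwarz inequality,
\[
e^{2Ns\delta}\le\Lambda(s)\le e^{Ns\delta}+\big(\Lambda(2s)\,G^{\otimes2}(R_{12}\ge q_*+\delta)\big)^{1/2}.
\]
Since $\Lambda(2s)\le e^{CN\delta^3}$, this proves the lower bound in \eqref{eq:tail}.
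\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ultra}]
There are at most $(N+1)^3$ possible overlap matrices. For those with $q+a\le q_*+\delta_0$, combine Propositions \ref{prop:three} and \ref{prop:guerra} with \eqref{eq:Zlower}. For the others, Proposition \ref{prop:upper} gives the bound $\exp(-cN\delta_0^3+C\Delta)$. This suffices because $ab^2\le\delta_0^2$.
\end{proof}

\section{Proof of Theorem \ref{thm: dyn-label}}\label{sec:dyn}\makeatletter\@namedef{r@thm: dyn-label}{{3}{}}\makeatother
We may assume $\eps<q_*/10$, and we prove the theorem with $3\eps$ in place of $\eps$. Let $\delta_0$ be given by Theorem \ref{thm:ultra} with $\eta=\eps$. Put
\[
\zeta=\min(\delta_0,\eps)/20,\qquad\omega=\zeta^2/10,\qquad\cN(\sigma)=\{\tau:R(\sigma,\tau)\ge q_*-\omega\}.
\]
Fix a realization of the disorder for which Theorem \ref{thm:ultra} and Propositions \ref{prop:upper} and \ref{prop:lower} hold. In particular,
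\begin{equation}\label{eq:macro}
G^{\otimes2}(R_{12}>q_*+\omega)\le e^{-cN}.
\end{equation}

\begin{lemma}\label{lem:heavy}
There is $A=C\Delta$ such that $B=\{\sigma:G(\cN(\sigma))<e^{-A}\}$ has $G(B)\le e^{-\Delta}$.
\end{lemma}
\begin{proof}
Let $s=L\Delta/N$ and $A=Ns+\Delta$, and suppose $G(B)>e^{-\Delta}$. By the definition of $B$,
\[
\big\langle e^{Ns(R_{12}-q_*)}\big\rangle_B\le e^{-Ns\omega}+e^{Ns(1-q_*)-A+\Delta}\le2e^{-L\omega\Delta}.
\]
By Proposition \ref{prop:lower} the left side is at least $e^{-C\Delta}$, with $C$ independent of $L$. This is impossible for a large constant $L$.
\end{proof}

\begin{lemma}\label{lem:triangle}
We have $G^{\otimes3}\big(R_{12}\ge q_*-\omega,\ |R_{13}-R_{23}|>\zeta\big)\le e^{-cN}$.
\end{lemma}
\begin{proof}
Fix $\sigma^3$. Let $E$ be the set of pairs $(\sigma,\tau)$ with $R(\sigma,\tau)\ge q_*-\omega$ and $R(\sigma-\tau,\sigma^3)>\zeta$. By symmetry it is enough to bound $\pi=G^{\otimes2}(E)$.

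Let $k=\lceil1/\omega\rceil$, and draw $\xi^1,\dots,\xi^k,\tau^1,\dots,\tau^k$ independently from $G$. By Jensen's inequality, applied twice, all $k^2$ pairs $(\xi^i,\tau^j)$ lie in $E$ with probability at least $\pi^{k^2}$. On that event the averages $\bar\xi$ and $\bar\tau$ satisfy $|\bar\xi-\bar\tau|^2>N\zeta^2$. If, in addition, all overlaps between distinct samples were at most $q_*+\omega$, we would have
\[
|\bar\xi-\bar\tau|^2/N\le2(q_*+\omega+1/k)-2(q_*-\omega)\le6\omega<\zeta^2 .
\]
So \eqref{eq:macro} gives $\pi^{k^2}\le2k^2e^{-cN}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dyn}]
For $\sigma\notin B$ let $v(\sigma)$ be the barycenter of $G(\cdot\,|\cN(\sigma))$, and let $v=0$ on $B$. By \eqref{eq:macro},
\[
|v|^2/N\le q_*+\omega+e^{2A-cN}\le q_*+\eps .
\]

Let $\delta=LN^{-2/9}$ with $L$ a large constant, and let $K=\lfloor\eps/\delta\rfloor$. Suppose that $n\le2^K$ and that consecutive configurations differ in at most $\zeta N/2$ coordinates. With probability at least $1-(n+1)e^{-\Delta}$, no $\sigma_j$ lies in $B$. On this event, and conditionally on the whole sequence, draw independent $\tau_j$ from $G(\cdot\,|\cN(\sigma_j))$.

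Each $\tau_j$ has conditional density at most $e^A$ with respect to $G$. So for distinct $i,j,k$, the laws of $(\sigma_j,\tau_j,\tau_i)$ and $(\tau_i,\tau_j,\tau_k)$ on this event are at most $e^{3A}G^{\otimes3}$. Define
\[
r_{ij}=R(\tau_i,\tau_j)\quad(i\ne j),\qquad r_{ii}=R(\tau_i,\sigma_i)\ge q_*-\omega .
\]
Apply Lemma \ref{lem:triangle} and Theorem \ref{thm:ultra}, noting that $ab^2\ge\delta^3=L^3\Delta/N$ when $b\ge\delta$. For large $L$, a union bound shows that the following hold with probability at least $1-e^{-\Delta/2}$:
\begin{enumerate}
\item[(i)] $|r_{ij}-R(\tau_i,\sigma_j)|\le\zeta$ for all $i,j$;
\item[(ii)] there are no distinct $i,j,k$ with $r_{ik}\in[\eps,q_*-\eps]$ and $\min(r_{ij},r_{jk})-r_{ik}\in[\delta,\delta_0]$.
\end{enumerate}
By (i) and the bound on the steps, the symmetric array $r$ changes by at most $3\zeta$ when one of its indices changes by one.

Put $q_l=q_*-\eps-l\delta$. We show by induction on $l\le K$ that
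\begin{equation}\label{eq:doubling}
r_{ik}\ge q_l\qquad\text{whenever }|i-k|\le2^l .
\end{equation}
For $l=0$ this holds because $\omega+3\zeta\le\eps$. Suppose it holds for $l$ and fails for $l+1$. Choose $i<k\le i+2^{l+1}$ with $r_{ik}<q_{l+1}$, and with $k$ minimal given $i$. Then $r_{ik}\ge q_{l+1}-3\zeta$, so $r_{ik}\in[\eps,q_*-\eps]$. Consider
\[
\varphi(j)=\min(r_{ij},r_{jk})-r_{ik},\qquad i\le j\le k .
\]
We have $\varphi(i)=\varphi(k)=0$. At the midpoint, $\varphi>q_l-q_{l+1}=\delta$ by the induction hypothesis. The first $j$ with $\varphi(j)\ge\delta$ therefore lies strictly between $i$ and $k$, and satisfies $\varphi(j)\le\delta+3\zeta\le\delta_0$. This contradicts (ii) and proves \eqref{eq:doubling}.

Taking $l=K$ and using (i), we get $R(\tau_0,\sigma_j)\ge q_*-2\eps-\zeta$ for all $j\le n$. By Markov's inequality, outside a set of sequences of probability at most $Ce^{-\Delta/2}$, this event has conditional probability at least $1-\zeta$ given $(\sigma_0,\dots,\sigma_n)$. For the remaining sequences, averaging over $\tau_0$ gives
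\[
R(v(\sigma_0),\sigma_j)\ge q_*-2\eps-3\zeta\ge q_*-3\eps\qquad\text{for all }j\le n .
\]
Since $2^K\ge\exp(cN^{2/9})$, the theorem follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:glauber}]
The dynamics is a chain of single-site updates that preserves $G$, run with an independent Poisson clock of rate $N$. Apply Theorem \ref{thm:dyn} to this chain with a small $\eps'>0$, and decrease $c$. For $t\le\exp(cN^{2/9})$, the stationary process satisfies $R(v(\sigma_0),\sigma_t)\ge q_*-\eps'$ with probability $1-o(1)$, uniformly in $t$.

By spin-flip symmetry, the half-space $\{\tau:R(v(\sigma_0),\tau)>0\}$ has Gibbs mass at most $1/2$ for each fixed $\sigma_0$. The bound on the total variation distance follows.

For maps $f,f':\Sigma_N\to\mathbb{R}^N$, let $[f,f']=\sum_\sigma G(\sigma)R(f(\sigma),P_tf'(\sigma))$. By reversibility this form is symmetric and positive semidefinite. We have $[v,v]\le q_*+\eps'$, and $[v,\mathrm{id}]\ge q_*-2\eps'$ for the identity map $\mathrm{id}$. By the Cauchy--Schwarz inequality,
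\[
[\mathrm{id},\mathrm{id}]\ge\frac{(q_*-2\eps')^2}{q_*+\eps'},
\]
which is at least $q_*-\eps$ when $\eps'$ is small.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AL} P. M. Aronow and P. Lopatto, Quantitative Parisi formulas and fluctuations in the Sherrington--Kirkpatrick model, arXiv:2609.09103 (2026).
\bibitem{AL2} P. M. Aronow and P. Lopatto, Overlap structure of mixed even $p$-spin models, arXiv:2609.17442 (2026).
\bibitem{AC} A. Auffinger and W.-K. Chen, On properties of Parisi measures, \emph{Probab. Theory Related Fields} 161 (2015).
\bibitem{BAJ} G. Ben Arous and A. Jagannath, Spectral gap estimates in mean field spin glasses, \emph{Comm. Math. Phys.} 361 (2018).
\bibitem{Bil} A. Billoire, Distribution of time scales in the Sherrington--Kirkpatrick model, \emph{J. Stat. Mech.} (2010), P11034.
\bibitem{BFM} A. Billoire, S. Franz and E. Marinari, On the tail of the overlap probability distribution in the Sherrington--Kirkpatrick model, arXiv:cond-mat/0206224 (2002).
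\bibitem{BD} M. Bou\'e and P. Dupuis, A variational representation for certain functionals of Brownian motion, \emph{Ann. Probab.} 26 (1998).
\bibitem{Chen} W.-K. Chen, A Gaussian convexity for logarithmic moment generating functions with applications in spin glasses, preprint (2023).
\bibitem{DH} H. Du and B. Huang, Overlap distribution of the critical Sherrington--Kirkpatrick model, arXiv:2608.08752 (2026).
\bibitem{FPV1} S. Franz, G. Parisi and M. A. Virasoro, The replica method on and off equilibrium, \emph{J. Phys. I France} 2 (1992).
\bibitem{FPV2} S. Franz, G. Parisi and M. A. Virasoro, Free-energy cost for ultrametricity violations in spin glasses, \emph{Europhys. Lett.} 22 (1993).
\bibitem{Guerra} F. Guerra, Broken replica symmetry bounds in the mean field spin glass model, \emph{Comm. Math. Phys.} 233 (2003).
\bibitem{LS} B. Landon and P. Sosoe, Fluctuations of the overlap at low temperature in the 2-spin spherical SK model, \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 58 (2022).
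\bibitem{Lop} P. Lopatto, Full replica symmetry breaking in the Sherrington--Kirkpatrick model, arXiv:2607.11756 (2026).
\bibitem{NS} V. L. Nguyen and P. Sosoe, Central limit theorem near the critical temperature for the overlap in the 2-spin spherical SK model, arXiv preprint (2018).
\bibitem{OAI} OpenAI, Stretched-exponential barriers for typical SK initial states, preprint, September 24, 2026, \texttt{github.com/openai/math}.
\bibitem{Pan13} D. Panchenko, The Parisi ultrametricity conjecture, \emph{Ann. of Math.} 177 (2013).
\bibitem{PanBook} D. Panchenko, \emph{The Sherrington--Kirkpatrick Model}, Springer, 2013.
\bibitem{Pan18} D. Panchenko, Free energy in the mixed $p$-spin models with vector spins, \emph{Ann. Probab.} 46 (2018).
\bibitem{RM} G. J. Rodgers and M. A. Moore, Distribution of barrier heights in infinite-range spin glass models, \emph{J. Phys. A} 22 (1989).
\bibitem{Sel} M. Sellke, Exponentially slow mixing of the low temperature SK model, arXiv:2511.22621 (2025).
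\bibitem{Tal06} M. Talagrand, The Parisi formula, \emph{Ann. of Math.} 163 (2006).
\bibitem{Tal07} M. Talagrand, Large deviations, Guerra's and A.S.S. schemes, and the Parisi hypothesis, \emph{J. Stat. Phys.} 126 (2007).
\end{thebibliography}
\end{document}
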